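\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\DC}{{\rm DC}_{\tau,\gamma}}
\newcommand{\mes}{\operatorname{mes}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Localization for finitely smooth potentials]{Localization for quasi-periodic Schr\"odinger operators on $\Z^d$ with finitely smooth potentials of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization and dynamical localization for quasi-periodic Schr\"odinger operators on $\Z^d$ with small hopping, for almost every phase and almost every Diophantine frequency. The potential is any function of class $C^{m,\alpha}$ on the circle that takes each value at most $m$ times, counted with multiplicity. This covers every $C^\infty$ potential without flat points, and in particular every smooth Morse potential. For every Diophantine frequency we obtain H\"older continuity of the integrated density of states with any exponent below $1/m$, at most logarithmic transport for all phases and, for $d=1$, positivity of the Lyapunov exponent at all energies. The proof is a multi-scale analysis showing that the total multiplicity of the resonant phases never increases.
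\end{abstract}
\maketitle

\section{Introduction}
We study the operators
\begin{equation}\label{model}
H(\theta)=\varepsilon\Delta+v(\theta+x\cdot\omega)\delta_{x,y},\qquad x,y\in\Z^d,
\end{equation}
on $\ell^2(\Z^d)$. Here $\Delta$ is the adjacency operator of $\Z^d$, $\varepsilon>0$, and $\theta\in\T=\R/\Z$. We write $|x|=\max_i|x_i|$, fix $\tau>d$ and $\gamma>0$, and take the frequency in
\[
\DC=\{\omega\in[0,1]^d:\ \|x\cdot\omega\|_\T\ge\gamma|x|^{-\tau}\text{ for all }x\in\Z^d\setminus\{0\}\}.
\]
For $f\in C^m(\T)$, let $\operatorname{ord}_\theta f$ be the least $j\in\{0,\dots,m\}$ with $f^{(j)}(\theta)\ne0$, or $m+1$ if there is no such $j$. The potential belongs to the following class of finite multiplicity.
\begin{itemize}
\item[({\bf FM}$_m$)] $v\in C^{m,\alpha}(\T,\R)$ for some $0<\alpha\le1$, and
\[
\sum_{\theta\in\T}\operatorname{ord}_\theta(v-E)\le m\qquad\text{for every }E\in\R.
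\]
\end{itemize}

\begin{rem}
A Morse function with $m$ critical points satisfies (FM$_m$) as soon as it is $C^{m,\alpha}$. Indeed, each of its $m$ closed arcs of monotonicity contains at most one root of $v-E$, and a double root lies on two arcs. More generally, let $v\in C^\infty$ have at each point a nonzero derivative of some positive order. Then Rolle's theorem and compactness give (FM$_m$) for some $m$.
\end{rem}

The known localization theorems for \eqref{model} fall into two groups. The first prescribes the \emph{shape} of $v$ and asks for little regularity. Monotone potentials were treated on $\Z$ by Jitomirskaya and Kachkovskiy \cite{JK19}, and on $\Z^d$ by Cao, Shi and Zhang \cite{CSZ24b} and by Kachkovskiy, Parnovski and Shterenberg \cite{KPS24}. The study of $C^2$ potentials with exactly two nondegenerate critical points (cosine type) goes back to Sinai \cite{Sin87} and Fr\"ohlich, Spencer and Wittwer \cite{FSW90}. For this class, Wang and Zhang \cite{WZ15} proved uniform positivity of the Lyapunov exponent, Forman and VandenBoom \cite{FV21} proved localization without a symmetry assumption, and the theory was carried to $\Z^d$ in \cite{CSZ23,CSZ24a}. The multi-scale proofs in this group show that the Rellich functions, that is, the finite volume eigenvalues as functions of $\theta$, keep the shape of $v$.

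The second group allows any shape but needs bounds on \emph{infinitely many derivatives}. For analytic $v$ we mention Sorets and Spencer \cite{SS91}, Bourgain and Goldstein \cite{BG00}, Goldstein and Schlag \cite{GS08}, and the recent work \cite{CSZ26}. Gevrey potentials with a transversality condition were treated by Eliasson \cite{Eli97} and Klein \cite{Kle05}.

For a finitely smooth potential of general shape, the available results remove a set of energies (Bjerkl\"ov \cite{Bje05}) or modify the potential randomly at every scale (Chan \cite{Cha08}, Chulaevsky \cite{Chu12}). The examples of Wang and You \cite{WY13} show that the analytic theory can fail in the smooth category. To our knowledge, even positivity of the Lyapunov exponent at all energies was open for a general $C^\infty$ Morse potential with two wells at large coupling.

The obstacle is that a resonance of several sites can make a Rellich function more degenerate than $v$. If the degeneracy grew from scale to scale, as it is allowed to do in \cite{Eli97}, any finite number of derivatives would be used up. We prove that it does not grow. In \cite{CSZ24b} each energy has a single resonant phase at every scale. We extend this from one phase to $m$ phases counted with multiplicity.

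\subsection{Main results}
Let $\{e_x\}$ be the standard basis of $\ell^2(\Z^d)$.

\begin{thm}\label{main1}
Let $d\ge1$ and let $v$ satisfy {\rm(FM$_m$)}. There is $\varepsilon_0=\varepsilon_0(v,d,\tau,\gamma)>0$ such that for each $0<\varepsilon\le\varepsilon_0$ and almost every $(\theta,\omega)\in\T\times\DC$ the following hold.
\begin{enumerate}
\item $H(\theta)$ has pure point spectrum, and every eigenfunction satisfies
\[
\limsup_{|x|\to\infty}|x|^{-1}\ln|\psi(x)|\le-\tfrac12|\ln\varepsilon|.
\]
\item For every $y\in\Z^d$ and $p>0$,
\[
\sup_{t\in\R}\sum_x|x|^p|\langle e_x,e^{-itH(\theta)}e_y\rangle|^2<\infty.
\]
\end{enumerate}
\end{thm}

The next theorem excludes no Diophantine frequency. Denote the density of states measure by $\mathcal N(I)=\int_\T\langle e_0,\chi_I(H(\theta))e_0\rangle\,d\theta$.

\begin{thm}\label{main2}
Let $v$ and $\varepsilon$ be as in Theorem \ref{main1}. For every $\omega\in\DC$ the following hold.
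\begin{enumerate}
\item There is $C=C(v,d,\tau,\gamma)$ such that for all $E\in\R$ and $0<\eta<1/3$,
\[
\mathcal N([E-\eta,E+\eta])\le C\eta^{1/m}|\ln\eta|^C.
\]
\item If $d=1$, the Lyapunov exponent satisfies $\mathcal L(E)\ge\frac12|\ln\varepsilon|$ for all $E\in\R$.
\item For every $p>0$ there is $C_p$ such that for all $\theta\in\T$ and $T\ge2$,
\[
\frac2T\int_0^\infty e^{-2t/T}\sum_x|x|^p|\langle e_x,e^{-itH(\theta)}e_0\rangle|^2\,dt\le C_p(\ln T)^p.
\]
\end{enumerate}
\end{thm}

\begin{rem}
By (3), covariance and the Guarneri--Combes--Last bound \cite{Las96}, $H(\theta)$ has no absolutely continuous spectrum for any $\theta$ and any $\omega\in\DC$.
\end{rem}

\begin{rem}
The theorems do not contain all the results quoted above. For cosine-type potentials, localization is known in $C^2$ and for every Diophantine frequency. Theorem \ref{main1} needs $C^{2,\alpha}$ in that case and omits a null set of frequencies. The discontinuous potentials of \cite{CSZ24b,KPS24} lie outside our class. We do not claim that the regularity $C^{m,\alpha}$ is optimal.
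\end{rem}

\subsection{Main new ingredients of the proof}
\subsubsection{Multiplicity without determinants}
For analytic $v$ one counts complex zeros of determinants or of Schur complements \cite{Bou00,GS08}. We count instead the small singular values of multiplication by the Taylor polynomial of $H(\theta+t)-E$ modulo $t^{m+1}$. This is an approximate form of the description of multiplicity by Jordan chains \cite{GS71}. The count uses only $m$ derivatives, and it is additive over distant regions. Hermite interpolation shows that it cannot increase when a root splits into nearby roots (Lemma \ref{merge}). This lemma takes the place of Rouch\'e's theorem.

\subsubsection{A Sard-type estimate for Rellich functions}
The usual removal of double resonances \cite{BG00} needs more regularity than we have. We show that the relevant Rellich functions have a lower bound on their slope outside a small set of phases (Lemma \ref{slope}). The argument follows Yomdin's idea of local polynomial approximation \cite{Yom83}. It works because the smoothness $m+\alpha$ exceeds the multiplicity $m$, and it needs no separation of eigenvalues.

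\subsection{Outline of the inductive scheme}
Fix the energy. Two statements are proved together. Statement ${\bf M}(\rho)$ says that at resolution $\rho$ the resonant phases have total multiplicity at most $m$, when phases on one short orbit segment are counted only once. Statement ${\bf D}(L)$ says that solutions decay exponentially across a nonresonant cube of size $L$.

By the Diophantine condition, ${\bf M}$ makes the resonant sites sparse, and this gives ${\bf D}$ at the next scale. Conversely, suppose ${\bf M}$ fails at a fine resolution. Using ${\bf D}$, we cut the offending approximate solutions into small pieces. We translate the pieces along the orbit and merge those with nearby phases. This violates ${\bf M}$ at a coarser resolution.

\subsection{Notation}
We put $Q_L=\{x\in\Z^d:|x|\le L\}$. The norm $\|\cdot\|$ is the $\ell^2$ norm, and $\|\psi\|_\Lambda=\max_{x\in\Lambda}|\psi(x)|$. We always assume $\varepsilon\le\min(1/(2d),e^{-2})$, and we set $g=\frac12|\ln\varepsilon|\ge1$. Energies belong to $\mathcal I=[-\|v\|_\infty-2,\|v\|_\infty+2]$ unless stated otherwise. Constants $C,c>0$, and the meaning of ``large'' and ``small'', depend only on $v,m,\alpha,d,\tau,\gamma$ unless another dependence is indicated. In particular they do not depend on $\varepsilon$, $E$, $\theta$ or $\omega\in\DC$.

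Resonance is measured by
\begin{equation}\label{sL}
s_L(\theta)=s_L(\theta,E)=\min\{\|(H(\theta)-E)\phi\|:\ \|\phi\|=1,\ \operatorname{supp}\phi\subset Q_L\}.
\end{equation}
The norm in \eqref{sL} is taken on all of $\Z^d$, so the boundary of the cube creates no resonances. The function $s_L$ is $1$-Lipschitz in $E$.

\subsection{Organization of the paper}
Section \ref{mult} introduces approximate multiplicities. Section \ref{msa} contains the multi-scale analysis. Section \ref{weg} gives a Wegner estimate and proves Theorem \ref{main2}. Section \ref{loc} proves Theorem \ref{main1}.

\section{Approximate multiplicities}\label{mult}
In this section $\varepsilon=0$ is allowed. For $0\le j\le m$ put $H_j(\theta)=\frac1{j!}\partial_\theta^j(H(\theta)-E)$. These operators have norm at most $C$, and they are diagonal for $j\ge1$.

For $1\le k\le m+1$, let $\mathcal P_k$ be the space of polynomials $\psi(t)=\sum_{j<k}\psi_jt^j$ with $\psi_j\in\ell^2(\Z^d)$, normed by $\|\psi\|^2=\sum_j\|\psi_j\|^2$. We say that $\psi$ is supported in $\Lambda$ if every $\psi_j$ is. Define an operator on $\mathcal P_k$ by
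\[
J_k(\theta)\psi=\Big(\sum_{j<k}H_j(\theta)t^j\Big)\psi(t)\mod t^k.
\]

\begin{defn}
Let $\Lambda\subset\Z^d$ be finite. We denote by $\mu_k(\theta,\Lambda,\eta)$ the largest dimension of a subspace of $\mathcal P_k$ whose elements are supported in $\Lambda$ and satisfy $\|J_k(\theta)\psi\|\le\eta\|\psi\|$. We write $\mu=\mu_{m+1}$.
\end{defn}

Equivalently, $\mu_k$ counts the singular values $\le\eta$ of the restriction of $J_k(\theta)$ to polynomials supported in $\Lambda$. The following properties are immediate.
\begin{itemize}
\item[(P1)] $\mu_k$ is nondecreasing in $\Lambda$, $\eta$ and $k$. For the last claim, multiply by a power of $t$. Also, $s_L(\theta)\le\eta$ if and only if $\mu_1(\theta,Q_L,\eta)\ge1$.
\item[(P2)] $\mu_k(\theta,\Lambda,\eta)=\mu_k(\theta+y\cdot\omega,\Lambda-y,\eta)$ for $y\in\Z^d$.
\item[(P3)] If the sets $\Lambda_i$ have mutual distances at least $3$, then
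\[
\mu_k\Big(\theta,\bigcup_i\Lambda_i,\eta\Big)=\sum_i\mu_k(\theta,\Lambda_i,\eta),
\]
because the restricted operator is an orthogonal direct sum.
\end{itemize}

The first lemma says that multiplicity $k$ is already visible modulo $t^k$.

\begin{lem}\label{trunc}
There is $\kappa\in(0,1]$ such that, for $1\le k\le m+1$,
\[
\mu(\theta,\Lambda,\eta)\ge k\quad\Longrightarrow\quad\mu_k(\theta,\Lambda,C\eta^\kappa)\ge k.
\]
\end{lem}
\begin{proof}
First let $H_0,\dots,H_m:X\to Y$ be arbitrary linear maps between finite dimensional spaces, and form $J_{m+1}$ and $J_k$ from them. Suppose $\dim\ker J_{m+1}\ge k$. Multiplication by $t$ modulo $t^{m+1}$ is a nilpotent operator on this kernel, so it has an invariant subspace of dimension $k$. That subspace is annihilated by $t^k$. Its elements therefore have the form $t^{m+1-k}\phi$ with $\deg\phi<k$ and $J_k\phi=0$. Hence $\dim\ker J_k\ge k$.

Now take a $k$-dimensional subspace as in the definition of $\mu(\theta,\Lambda,\eta)$. Let $X\subset\ell^2(\Lambda)$ be spanned by the coefficients of its elements, and let $Y=\sum_jH_j(\theta)X$. Then $\dim X\le(m+1)^2$ and $\dim Y\le(m+1)^3$.

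For each of these finitely many pairs of dimensions, consider all tuples of matrices $(H_0,\dots,H_m)$ with norms at most $C$. They form a compact semialgebraic set. On it, let $f_1$ and $f_2$ be the $k$-th smallest singular values of $J_{m+1}$ and $J_k$. Both are continuous and semialgebraic, and we have shown that $f_2=0$ wherever $f_1=0$. The {\L}ojasiewicz inequality \cite[Corollary 2.6.7]{BCR98} states that for such a pair $f_2\le Cf_1^\kappa$ with some $\kappa\in(0,1]$. Apply this to the maps $H_j(\theta):X\to Y$, written in orthonormal bases. For them $f_1\le\eta$.
\end{proof}

The second lemma adds up the multiplicities of nearby phases.

\begin{lem}\label{merge}
Let $0<\rho,\delta\le1$, and let $t_1,\dots,t_n\in\R$ satisfy $\rho\le|t_i-t_j|\le\delta$ for $i\ne j$. Let $k_j\ge1$ and $k=\sum_jk_j\le m+1$. If $\mu_{k_j}(t_j,\Lambda,\eta)\ge k_j$ for all $j$, then
\[
\mu\big(t_1,\Lambda,C(\delta^\alpha+\rho^{-m}\eta)\big)\ge k.
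\]
\end{lem}
\begin{proof}
Put $u_j=t_j-t_1$ and $q(t)=\prod_j(t-u_j)^{k_j}$. Let $H^q(t)$ be the Hermite interpolation polynomial, of degree less than $k$, of $t\mapsto H(t_1+t)-E$ at the roots of $q$. Define $J^q\psi=H^q\psi\mod q$ on $\mathcal P_k$.

In Newton's form, the coefficients of $H^q$ are divided differences of orders $i\le m$ with nodes in $[-\delta,\delta]$. Since $v\in C^{m,\alpha}$, they differ from $H_i(t_1)$ by at most $C\delta^\alpha$ in norm. The coefficients of $q(t)-t^k$ are $O(\delta)$. Therefore
\begin{equation}\label{Jq}
\|J^q-J_k(t_1)\|\le C\delta^\alpha.
\end{equation}

Let $\mathcal T:\mathcal P_k\to\bigoplus_j\mathcal P_{k_j}$ send $\psi$ to the tuple $(\psi(u_j+t)\bmod t^{k_j})_j$. This map is a bijection, and both it and its inverse preserve the property of being supported in $\Lambda$. By the Leibniz rule,
\[
\mathcal TJ^q=\Big(\bigoplus_jJ_{k_j}(t_j)\Big)\mathcal T.
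\]
Clearly $\|\mathcal T\|\le C$. To invert $\mathcal T$, list the nodes in increasing order with repetitions and use Newton's formula. A divided difference over consecutive nodes is either one of the given Taylor coefficients, or a difference of two divided differences of lower order divided by a number at least $\rho$. Thus $\|\mathcal T^{-1}\|\le C\rho^{-m}$.

Let $\mathcal V_j\subset\mathcal P_{k_j}$ be subspaces of dimension $k_j$ given by the hypothesis. On the $k$-dimensional space $\mathcal T^{-1}\bigoplus_j\mathcal V_j$ we have
\[
\|J^q\psi\|\le\|\mathcal T^{-1}\|\,\eta\,\|\mathcal T\psi\|\le C\rho^{-m}\eta\|\psi\|.
\]
The claim follows from \eqref{Jq} and (P1).
\end{proof}

\section{Multi-scale analysis}\label{msa}
\subsection{Inductive hypotheses}
With $\kappa$ from Lemma \ref{trunc}, define in order
\begin{gather*}
a=\frac1{2\tau},\qquad B=1+\frac{m+1}\kappa,\qquad A=\frac{B+1}\alpha,\qquad B_1=2d+4\tau B,\\
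n_0=(m+1)^2,\qquad b=\min\Big\{aA^{-n_0-2},\ \frac1{2(m+1)(B_1+4\tau B)}\Big\}.
\end{gather*}
Note that $A\ge2$ and $b\le1/(4\tau)$. For small $\rho$ and $L\le\rho^{-a}$, the Diophantine condition gives
\begin{equation}\label{dio}
\|x\cdot\omega\|_\T>\rho\qquad\text{for }0<|x|\le3L.
\end{equation}

\begin{defn}
Phases $\theta_1,\dots,\theta_n$ are \emph{$(L,\rho)$-separated} if $\|\theta_i-\theta_j-x\cdot\omega\|_\T>\rho$ whenever $i\ne j$ and $|x|\le3L$.
\end{defn}

Fix $E\in\mathcal I$ and $\omega\in\DC$, and put $g_L=(1+L^{-1/8})g$.

\medskip\noindent{\bf Hypothesis ${\bf M}(\rho)$.}
For every $L\in[\rho^{-b},\rho^{-a}]$ and every $(L,\rho)$-separated family $\{\theta_i\}$,
\[
\sum_i\mu(\theta_i,Q_L,\rho^B)\le m.
\]

\noindent{\bf Hypothesis ${\bf D}(L)$} ($L$ an integer).
If $s_L(\theta)\ge e^{-L^{1/4}}$, then every $\psi:\Z^d\to\C$ satisfies
\[
|\psi(0)|\le\frac{L^{B_1}}{s_L(\theta)}\|(H(\theta)-E)\psi\|_{Q_L}+e^{-g_LL}\|\psi\|_{Q_{L+1}}.
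\]

By translation, ${\bf D}(L)$ applies at any site $x$, with $s_L(\theta+x\cdot\omega)$ in place of $s_L(\theta)$.

\begin{thm}\label{ind}
There are $\rho_0,L_0,\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, $E\in\mathcal I$ and $\omega\in\DC$, the statement ${\bf M}(\rho)$ holds for all $\rho\le\rho_0$ and ${\bf D}(L)$ holds for all $L\ge L_0$.
\end{thm}

\subsection{The initial scales}
\begin{prop}\label{init}
There is $\rho_*>0$ with the following property. For any $\rho_1\le\rho_*$ and $L_1\ge2$ there is $\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$, ${\bf M}(\rho)$ holds for $\rho_1\le\rho\le\rho_*$ and ${\bf D}(L)$ holds for $2\le L\le L_1$.
\end{prop}
\begin{proof}
Let $\mu^0(\varphi,\eta)$ denote $\mu(\varphi,\{0\},\eta)$ for $\varepsilon=0$. We claim that for small $\rho$, uniformly in $E\in\mathcal I$,
\begin{equation}\label{single}
\sum_j\mu^0(\varphi_j,2\rho^B)\le m\qquad\text{if }\|\varphi_i-\varphi_j\|_\T\ge\rho\text{ for }i\ne j.
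\end{equation}
Suppose this fails along a sequence $\rho\to0$. Keep at most $m+1$ of the points, with integers $1\le k_j\le\mu^0(\varphi_j,2\rho^B)$ whose sum is $m+1$. Along a subsequence the $k_j$ are constant, each $\varphi_j$ converges, and $E\to E_*$.

Group the points by their limits. Consider a group with limit $\varphi_*$ whose integers $k_j$ add up to $k$. Since $\rho^{\kappa B-m}\to0$, Lemmas \ref{trunc} and \ref{merge} give $\mu^0(\varphi_j,o(1))\ge k$ for a point $\varphi_j$ of the group. Singular values are continuous. So multiplication by the Taylor polynomial of $v-E_*$ at $\varphi_*$, modulo $t^{m+1}$, has a kernel of dimension at least $k$. This means $\operatorname{ord}_{\varphi_*}(v-E_*)\ge k$. Summing over the groups contradicts (FM$_m$), and \eqref{single} is proved.

Let $2d\varepsilon\le\rho_1^B$ and let $\{\theta_i\}$ be as in ${\bf M}(\rho)$. Since $\|\Delta\|\le2d$,
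\[
\sum_i\mu(\theta_i,Q_L,\rho^B)\le\sum_i\sum_{x\in Q_L}\mu^0(\theta_i+x\cdot\omega,2\rho^B).
\]
By separation and \eqref{dio}, the phases on the right are more than $\rho$ apart. Thus \eqref{single} gives ${\bf M}(\rho)$.

Next let $s=s_L(\theta)\ge e^{-L_1^{1/4}}$. Testing \eqref{sL} on $e_x$ shows that $|v(\theta+x\cdot\omega)-E|\ge s-2d\varepsilon\ge s/2$ on $Q_L$, once $\varepsilon_0$ is small in terms of $L_1$. Hence for $x\in Q_L$,
\[
|\psi(x)|\le\frac2s|((H(\theta)-E)\psi)(x)|+\frac{4d\varepsilon}s\|\psi\|_{x+Q_1}.
\]
Iterate $L$ times. Since $g_L\le\frac12(1+2^{-1/8})|\ln\varepsilon|$, we have $4d\varepsilon/s\le e^{-g_L}\le\frac12$ for small $\varepsilon_0$. This gives ${\bf D}(L)$.
\end{proof}

\subsection{Verification of the hypotheses at the general scale}
\subsubsection{Separation of the resonant sites}
For an integer $\ell$ put
\[
\mathcal R_\ell(\theta)=\{x:\ s_\ell(\theta+x\cdot\omega)\le\ell^{-4\tau B}\},\qquad K_\ell=\ell^{B_1+4\tau B}.
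\]
If $\ell$ is large and ${\bf D}(\ell)$ holds, then
\begin{equation}\label{good}
|\psi(x)|\le K_\ell\|(H(\theta)-E)\psi\|_{x+Q_\ell}+e^{-g_\ell\ell}\|\psi\|_{x+Q_{\ell+1}},\qquad x\notin\mathcal R_\ell(\theta).
\end{equation}

\begin{lem}\label{sparse}
Let $\ell$ be large and assume ${\bf M}(\ell^{-4\tau})$. For every $\theta$ there is $Z\subset\Z^d$ such that $\mathcal R_\ell(\theta)\subset Z+Q_{3\ell}$ and every set of diameter at most $\ell^3$ contains at most $m$ points of $Z$.
\end{lem}
\begin{proof}
Put $\rho=\ell^{-4\tau}$, so that $\rho^{-b}\le\ell\le\rho^{-a}$. By ${\bf M}(\rho)$ and (P1), an $(\ell,\rho)$-separated subset of $\{\varphi:s_\ell(\varphi)\le\rho^B\}$ has at most $m$ elements. Take a maximal one, $\{z_j\}$, and set
\[
Z_j=\{p\in\Z^d:\ \|\theta+p\cdot\omega-z_j\|_\T\le\rho\},\qquad Z=\bigcup_jZ_j.
\]
Maximality gives $\mathcal R_\ell(\theta)\subset Z+Q_{3\ell}$. Distinct points of one $Z_j$ are at distance at least $(\gamma/(2\rho))^{1/\tau}>\ell^3$.
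\end{proof}

\subsubsection{Verification of the decay estimate}
\begin{prop}\label{stepD}
Let $L$ be large and $\ell=\lfloor\sqrt L\rfloor$. Then ${\bf D}(\ell)$ and ${\bf M}(\ell^{-4\tau})$ imply ${\bf D}(L)$.
\end{prop}
\begin{proof}
Let $s=s_L(\theta)\ge e^{-L^{1/4}}$ and $h=\|(H(\theta)-E)\psi\|_{Q_L}$. Put $n=\lfloor L/(\ell+3)\rfloor$, $r_j=j(\ell+3)$ and $u_j=\|\psi\|_{Q_{r_j}}$ for $0\le j\le n$. Call $j<n$ good if the layer $S_j=\{x:r_j\le|x|\le r_j+1\}$ does not meet $\mathcal R_\ell(\theta)$. By Lemma \ref{sparse}, all but at most $7m$ indices are good.

If $j$ is good, \eqref{good} gives $\|\psi\|_{S_j}\le K_\ell h+e^{-g_\ell\ell}u_{j+1}$. The function $(H(\theta)-E)(\chi_{Q_{r_j}}\psi)$ is supported in $Q_L$ and bounded by $h+\|\psi\|_{S_j}$. By the definition of $s$,
\[
u_j\le s^{-1}|Q_L|^{1/2}(1+K_\ell)h+\zeta u_{j+1},\qquad\zeta:=e^{-g_\ell\ell+2L^{1/4}}\le\tfrac12.
\]
For the other indices we use $u_j\le u_{j+1}$. It follows that
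\[
|\psi(0)|\le2s^{-1}|Q_L|^{1/2}(1+K_\ell)h+\zeta^{\,n-7m}\|\psi\|_{Q_L}.
\]
The coefficient of $h$ is at most $s^{-1}L^{d+(B_1+4\tau B)/2}=s^{-1}L^{B_1}$. Finally, since $g_\ell\ge1$,
\[
(n-7m)(g_\ell\ell-2L^{1/4})\ge g(1+L^{-1/16})(1-CL^{-1/4})L\ge g_LL.\qedhere
\]
\end{proof}

\subsubsection{Verification of the multiplicity bound}
\begin{prop}\label{stepM}
Let $\rho$ be small and $\ell=\lfloor\rho^{-b/2}\rfloor$. Assume ${\bf D}(\ell)$, ${\bf M}(\ell^{-4\tau})$, and ${\bf M}(\rho^{A^{-j-2}})$ for $0\le j\le n_0$. Then ${\bf M}(\rho)$ holds.
\end{prop}
\begin{proof}
Suppose that $\rho^{-b}\le L\le\rho^{-a}$, that $\{\theta_i\}$ is $(L,\rho)$-separated, and that $\sum_i\mu(\theta_i,Q_L,\rho^B)\ge m+1$.

\smallskip\noindent{\it Step 1: cutting into pieces.}
Fix one phase $\theta=\theta_i$. Take $Z$ from Lemma \ref{sparse} and put $W=Z+Q_{(m+3)\ell}$. Let $\psi\in\mathcal P_{m+1}$ be supported in $Q_L$, with $\|\psi\|=1$ and $\|J_{m+1}(\theta)\psi\|\le\rho^B$. Its coefficients satisfy
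\[
(H(\theta)-E)\psi_j=(J_{m+1}(\theta)\psi)_j-\sum_{j'<j}H_{j-j'}(\theta)\psi_{j'},
\]
and the operators in the last sum are diagonal. Also $e^{-g_\ell\ell}\le\rho^B$. Hence \eqref{good} and induction on $j$ give
\[
|\psi_j(x)|\le(CK_\ell)^{j+1}\rho^B\qquad\text{if }\operatorname{dist}(x,\mathcal R_\ell(\theta))>j\ell.
\]
This applies to all $j\le m$ when $x\notin W$. Our constants satisfy $K_\ell^{m+1}\le\rho^{-1/4}$ and $|Q_L|^{1/2}\le C\rho^{-1/4}$, so $\|\psi-\chi_W\psi\|\le C\rho^{B-1/2}$. Thus $\|\chi_W\psi\|\ge\frac12$ and $\|J_{m+1}(\theta)\chi_W\psi\|\le\rho^{B-1}\|\chi_W\psi\|$. We conclude that
\begin{equation}\label{cut}
\mu(\theta,Q_L,\rho^B)\le\mu(\theta,Q_L\cap W,\rho^{B-1}).
\end{equation}

Join two points of $Z$ if their distance is at most $2(m+3)\ell+2$. A connected set of $m+1$ points would have diameter less than $\ell^3$. So every component has at most $m$ points. Therefore $Q_L\cap W$ splits into sets of diameter at most $\ell_0:=2m(m+4)\ell$, with mutual distances at least $3$.

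Apply \eqref{cut} and (P3) to every $\theta_i$. We obtain at most $m+1$ \emph{pieces}, labelled by $\nu$. Each consists of an index $i(\nu)$, a set $\Lambda_\nu\subset Q_L$ of diameter at most $\ell_0$, and an integer $k_\nu\ge1$, with
\begin{equation}\label{pieces}
\mu(\theta_{i(\nu)},\Lambda_\nu,\rho^{B-1})\ge k_\nu,\qquad\sum_\nu k_\nu=m+1.
\end{equation}
The sets of two pieces with the same index are at distance at least $3$. Choose $p_\nu\in\Lambda_\nu$ and put $\varphi_\nu=\theta_{i(\nu)}+p_\nu\cdot\omega$.

\smallskip\noindent{\it Step 2: choosing a coarser resolution.}
For $0\le j\le n_0+1$ put $\ell_j=10^j\ell_0$ and $\sigma_j=\rho^{A^{-j-1}}$. Write $\nu\sim_j\nu'$ if
\[
\|\varphi_\nu-\varphi_{\nu'}-x\cdot\omega\|_\T\le\sigma_j\qquad\text{for some }|x|\le\ell_j.
\]
These relations are reflexive and symmetric, and they increase with $j$. There are at most $n_0$ pairs of pieces, so $\sim_j$ coincides with $\sim_{j+1}$ for some $j\le n_0$. Fix this $j$. Since $2\sigma_j\le\sigma_{j+1}$ and $2\ell_j\le\ell_{j+1}$, the relation $\sim_j$ is transitive.

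Put $\sigma=\sigma_{j+1}$ and $L'=2\ell_j$. Choose one piece in each equivalence class. The phases of the chosen pieces are $(L',\sigma)$-separated, because $3L'\le\ell_{j+1}$. Moreover, by the choice of $b$,
\[
\sigma^{-b}\le\rho^{-b/2}\le L'\le C\rho^{-b/2}\le\sigma^{-a}.
\]
So ${\bf M}(\sigma)$ applies to these phases and the cube $Q_{L'}$.

\smallskip\noindent{\it Step 3: merging the pieces of one class.}
Fix a class, and let $\varphi\in\R$ represent the phase of its chosen piece. For each $\nu$ in the class, pick $|x_\nu|\le\ell_j$ and a real number
\[
t_\nu\equiv\varphi_\nu-x_\nu\cdot\omega\pmod1,\qquad|t_\nu-\varphi|\le\sigma_j=\sigma^A.
\]
For the chosen piece take $x_\nu=0$ and $t_\nu=\varphi$. With $y_\nu=p_\nu-x_\nu$ we have $t_\nu\equiv\theta_{i(\nu)}+y_\nu\cdot\omega$. By (P2) and \eqref{pieces},
\[
\mu(t_\nu,\Lambda_\nu-y_\nu,\rho^{B-1})\ge k_\nu,\qquad\Lambda_\nu-y_\nu\subset x_\nu+Q_{\ell_0}\subset Q_{L'}.
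\]

Let $\nu\ne\nu'$ be in the class. Since $L\ge\rho^{-b}$, we have $|y_\nu-y_{\nu'}|\le2L+2\ell_j\le3L$. There are three cases.
\begin{itemize}
\item If $i(\nu)\ne i(\nu')$, then $|t_\nu-t_{\nu'}|>\rho$ by separation.
\item If $i(\nu)=i(\nu')$ and $y_\nu\ne y_{\nu'}$, then $|t_\nu-t_{\nu'}|>\rho$ by \eqref{dio}.
\item Otherwise $t_\nu=t_{\nu'}$, and the sets $\Lambda_\nu-y_\nu$ and $\Lambda_{\nu'}-y_{\nu'}$ are at distance at least $3$.
\end{itemize}
Thus the distinct values $t$ among the $t_\nu$ are more than $\rho$ apart. By (P3) and (P1), each of them satisfies
\[
\mu(t,Q_{L'},\rho^{B-1})\ge k(t):=\sum_{\nu:\,t_\nu=t}k_\nu.
\]
Since $\kappa(B-1)=m+1$, Lemma \ref{trunc} gives $\mu_{k(t)}(t,Q_{L'},C\rho^{m+1})\ge k(t)$. Apply Lemma \ref{merge} with $\delta=2\sigma^A$. The resulting precision is
\[
C(\sigma^{A\alpha}+\rho)\le C\sigma^{B+1}\le\sigma^B.
\]
So $\mu(\varphi,Q_{L'},\sigma^B)$ is at least the sum of the $k_\nu$ over the class. The sum over all classes is then at least $m+1$, which contradicts ${\bf M}(\sigma)$.
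\end{proof}

\subsubsection{Proof of Theorem \ref{ind}}
Assign the size $\rho^{-1}$ to ${\bf M}(\rho)$ and the size $L^{4\tau}$ to ${\bf D}(L)$. Propositions \ref{stepD} and \ref{stepM} deduce each statement of large size $X$ from statements with sizes in $[X^c,X^{1/2}]$. Choose $X_0\ge\max(\rho_*^{-1},2^{4\tau})$ so large that both propositions apply to all sizes $X\ge X_0$. This choice does not depend on $\varepsilon$. Proposition \ref{init} then provides $\varepsilon_0$ for which all statements with sizes in $[X_0,X_0^{1/c}]$ hold. The others follow by induction.\qed

\section{The Wegner estimate and proof of Theorem \ref{main2}}\label{weg}
From now on $0<\varepsilon\le\varepsilon_0$.

\begin{prop}\label{wegner}
For large $L$, all $\omega\in\DC$, all $E\in\mathcal I$ and all $\eta>0$,
\[
\mes\{\theta\in\T:\ s_L(\theta,E)\le\eta\}\le L^C\eta^{1/m}.
\]
\end{prop}
\begin{proof}
Put $\rho=L^{-1/a}$, $\delta=\rho^A$ and $r=(\eta\rho^{-B-1})^{1/m}$. We may assume $r\le1$. Applied to a single phase, ${\bf M}(\rho)$ gives $\mu(\theta,Q_L,\rho^B)\le m$ for every $\theta$.

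Suppose an interval of length $\delta$ contains $m+1$ points with $s_L\le\eta$ and mutual distances at least $r$. Apply Lemma \ref{merge} with all $k_j=1$. It gives multiplicity at least $m+1$ at precision $C(\delta^\alpha+r^{-m}\eta)\le\rho^B$, which is impossible. So in each such interval our set has measure at most $2mr$. Its total measure is at most $Cr/\delta\le L^C\eta^{1/m}$.
\end{proof}

\subsection{The density of states}
We may assume that $E\in\mathcal I$ and that $\eta$ is small. Let $L=\lceil|\ln\eta|^4\rceil$ and $P=\chi_{[E-\eta,E+\eta]}(H(\theta))$. If $Pe_0\ne0$, the unit vector $\psi=Pe_0/\|Pe_0\|$ satisfies $\psi(0)=\|Pe_0\|$ and $\|(H(\theta)-E)\psi\|\le\eta$. We claim that
\[
\|Pe_0\|\le\min\{1,\ 2L^{B_1}\eta/s_L(\theta)\}.
\]
For $s_L(\theta)\ge\eta$ this follows from ${\bf D}(L)$, since $s_L\le C$. Otherwise it is trivial. Decompose dyadically in the values of $s_L$ and use Proposition \ref{wegner}. This gives
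\[
\int_\T\|Pe_0\|^2d\theta\le L^C\sum_{k\ge0}4^{-k}(2^k\eta)^{1/m}\le CL^C\eta^{1/m},
\]
which is (1).

\subsection{The Lyapunov exponent}
Let $d=1$ and $E\in\mathcal I$. By Proposition \ref{wegner}, for each large $L$ there is $\theta$ with $s_L(\theta)\ge e^{-L^{1/4}}$. Let $\psi$ solve $H(\theta)\psi=E\psi$ with $\psi(0)=1$ and $\psi(-1)=0$. Then ${\bf D}(L)$ gives $\|\psi\|_{Q_{L+1}}\ge e^{gL}$.

On the other hand, for a continuous $SL(2,\R)$ cocycle over an irrational rotation, the transfer matrices of length $n$ have norm at most $e^{(\mathcal L(E)+o(1))|n|}$, uniformly in $\theta$ \cite{Fur97}. Hence $\mathcal L(E)\ge g$.

If $E\notin\mathcal I$, then $|E-v|/\varepsilon\ge2/\varepsilon$. The same solution then grows by a factor at least $1/\varepsilon$ at each step. This proves (2).

\subsection{The transport bound}
Here constants may depend on $p$. It suffices to treat large $T$. Let $\psi_E=(H(\theta)-E-i/T)^{-1}e_0$. By Parseval's identity, the quantity in (3) equals
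\begin{equation}\label{pars}
\frac1{\pi T}\int_\R\sum_x|x|^p|\psi_E(x)|^2dE,\qquad\text{while}\qquad\frac1{\pi T}\int_\R\|\psi_E\|^2dE=1.
\end{equation}
By the Combes--Thomas estimate, the energies outside $\mathcal I$ and the sites with $|x|>T^2$ contribute $O(1)$.

Fix $E\in\mathcal I$, and put $\ell=\lceil\ln T\rceil$ and $n=\lceil2p\rceil+6$. By Lemma \ref{sparse}, there is an integer $r$ with $(2n+2)\ell\le r\le C\ell$ such that the shell $\{x:||x|-r|\le2n\ell\}$ does not meet $\mathcal R_\ell(\theta)$. Away from the origin, $(H(\theta)-E)\psi_E=i\psi_E/T$. So on the shell \eqref{good} gives
\[
|\psi_E(x)|\le(K_\ell/T+e^{-\ell})\|\psi_E\|_{x+Q_{\ell+1}}\le T^{-1/2}\|\psi_E\|_{x+Q_{\ell+1}}.
\]
Iterating $n$ times and using $\|\psi_E\|\le T$, we get $|\psi_E(x)|\le T^{1-n/2}$ for $|x|\in\{r,r+1\}$.

The function $(H(\theta)-E-i/T)\chi_{\{|x|>r\}}\psi_E$ is supported on these sites and obeys the same bound. Hence $\|\chi_{\{|x|>r\}}\psi_E\|\le Cr^{d/2}T^{2-n/2}\le T^{-p}$. It follows that
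\[
\sum_{|x|\le T^2}|x|^p|\psi_E(x)|^2\le(C\ell)^p\|\psi_E\|^2+1.
\]
Now \eqref{pars} gives (3).\qed

\section{Localization}\label{loc}
Let $\lambda_i(\theta,\omega)$, $1\le i\le|Q_L|$, be the Rellich functions of the Dirichlet restriction of $H(\theta)$ to $Q_L$, in nondecreasing order. By the min-max principle they are Lipschitz, with constant $C$ in $\theta$ and constant $CL$ in each component of $\omega$. If $s_L(\theta,E)\le\eta$, then $|E-\lambda_i(\theta,\omega)|\le\eta$ for some $i$.

\subsection{The slope of the Rellich functions}
Let $\delta$ be the reciprocal of a large integer. We call $\theta$ \emph{$\delta$-steep} for a function $\lambda$ if
\[
|\lambda(\theta+t)-\lambda(\theta)|\ge\delta^m|t|\qquad\text{for all }|t|\le\delta^2.
\]

\begin{lem}\label{slope}
Let $\omega\in\DC$, let $L$ be large, and let $\lambda=\lambda_i(\cdot,\omega)$. Then
\[
\mes\{\theta:\ s_L(\theta,\lambda(\theta))\le\delta^{m+1},\ \theta\text{ is not $\delta$-steep for }\lambda\}\le L^C\delta^{\alpha/(2m)}.
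\]
\end{lem}
\begin{proof}
Fix an interval $I$ of length $\delta$ and put $\beta=\delta^{m-1+\alpha/2}\ge\delta^m$. It suffices to bound the measure of our set inside $I$ by $L^C\delta^{1+\alpha/(2m)}$.

For $k\ge0$ divide $I$ into $2^k$ equal parts. On each part, replace every diagonal entry of the Dirichlet restriction by its Taylor polynomial of degree $m$ at the midpoint. Call the resulting matrix $M_k(\theta)$ and its $i$-th eigenvalue $\lambda^{(k)}(\theta)$. Then
\begin{equation}\label{taylor}
|\lambda-\lambda^{(k)}|\le C(2^{-k}\delta)^{m+\alpha}.
\end{equation}

On a part of generation $k+1$, the function $f=\lambda^{(k+1)}-\lambda^{(k)}$ is continuous and satisfies $F(\theta,f(\theta))=0$, where
\[
F(\theta,y)=\det\big(y-M_{k+1}(\theta)\otimes1+1\otimes M_k(\theta)\big).
\]
This polynomial is monic in $y$ and has degree at most $m|Q_L|^2$ in $\theta$. So all but finitely many values are taken by $f$ at most $m|Q_L|^2$ times. By Banach's indicatrix theorem, the variation of $f$ on the part is at most $2m|Q_L|^2\sup|f|$. Add up the parts and the jumps between them, use \eqref{taylor}, and sum over $k$. For the Lipschitz function $w=\lambda-\lambda^{(0)}$ this gives
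\[
\int_I|w'|\le L^C\sum_{k\ge0}2^k(2^{-k}\delta)^{m+\alpha}\le CL^C\delta^{m+\alpha}.
\]
By the Hardy--Littlewood maximal inequality, all $\theta\in I$ outside a set of measure $CL^C\delta^{m+\alpha}/\beta=CL^C\delta^{1+\alpha/2}$ satisfy
\begin{equation}\label{max}
|w(\theta+t)-w(\theta)|\le\beta|t|\qquad\text{whenever }\theta+t\in I.
\end{equation}

The graph of $\lambda^{(0)}$ lies on the curve $G=0$, where $G(\theta,y)$ is the square-free part of $\det(y-M_0(\theta))$. By B\'ezout's theorem, at most $L^C$ points of the curve have $\partial_yG=0$. Likewise, at most $L^C$ points have slope $\pm2\beta$, apart from components that are lines with that slope. Thus at most $L^C$ points divide $I$ into open intervals on which $\lambda^{(0)}$ is smooth and one of the following holds throughout.
\begin{itemize}
\item $|(\lambda^{(0)})'|>2\beta$. Then a point that satisfies \eqref{max} and is farther than $\delta^2$ from the endpoints of the interval is $\delta$-steep for $\lambda$.
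\item $|(\lambda^{(0)})'|\le2\beta$. Then by \eqref{taylor}, $\lambda$ stays within $C\delta^{m+\alpha/2}$ of one of its values $E_0$. The points of our set in this interval satisfy $s_L(\theta,E_0)\le C\delta^{m+\alpha/2}$. By Proposition \ref{wegner} they have measure at most $CL^C\delta^{1+\alpha/(2m)}$.
\end{itemize}
Adding the exceptional sets proves the claim.
\end{proof}

\subsection{Elimination of double resonances}
For large $n$ put
\begin{equation}\label{par}
\delta=2^{-n},\qquad R=\delta^{-2m},\qquad\eta=R^{-3d-3},\qquad L=\lceil|\ln\eta|^4\rceil.
\end{equation}
Then $L\le Cn^4$ and $\eta\ge e^{-L^{1/4}}$. Let $\Omega_n$ be the closed set of $(\theta,\omega)\in\T\times\DC$ for which there are $E\in\mathcal I$ and $R\le|x|\le R^3$ with
\[
s_L(\theta,E)\le\eta\quad\text{and}\quad s_L(\theta+x\cdot\omega,E)\le\eta.
\]

\begin{lem}\label{double}
$\sum_n\mes\Omega_n<\infty$.
\end{lem}
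\begin{proof}
If $(\theta,\omega)\in\Omega_n$, there are $x,i,j$ such that $s_L(\theta,\lambda_i(\theta,\omega))\le2\eta\le\delta^{m+1}$ and
\begin{equation}\label{res}
|\lambda_i(\theta,\omega)-\lambda_j(\theta+x\cdot\omega,\omega)|\le2\eta.
\end{equation}
By Lemma \ref{slope}, after removing a set of measure $L^C\delta^{\alpha/(2m)}$ we may assume that $\theta$ is $\delta$-steep for $\lambda_i(\cdot,\omega)$. Fix $x,i,j$, and let $Y$ be the set of $(\theta,\omega)\in[0,1)\times[0,1]^d$ with this property and \eqref{res}.

We may suppose $|x_1|=|x|\ge R$. Fix $\omega_2,\dots,\omega_d$, and replace the variables $(\theta,\omega_1)$ by $(\theta,\varphi)$, where $\varphi=\theta+x\cdot\omega\in\R$. Let $(\theta,\omega)$ and $(\theta',\omega')$ be points of $Y$ with the same $\varphi$ and with $|\theta-\theta'|\le\delta^2$. Then $|\omega_1-\omega_1'|\le|\theta-\theta'|/R$. Using \eqref{res} at both points, we get
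\[
\delta^m|\theta-\theta'|\le|\lambda_i(\theta',\omega)-\lambda_i(\theta,\omega)|\le4\eta+CLR^{-1}|\theta-\theta'|.
\]
Since $\delta^m=R^{-1/2}$, this forces $|\theta-\theta'|\le8\eta R^{1/2}$. So each section of $Y$ with fixed $\varphi$ has measure at most $C\eta R^{1/2}\delta^{-2}\le C\eta R^{3/2}$.

The variable $\varphi$ ranges over an interval of length $|x_1|+1$, and $d\theta\,d\omega_1=|x_1|^{-1}d\theta\,d\varphi$. Hence $\mes Y\le C\eta R^{3/2}$. Summing over $x,i,j$ gives
\[
\mes\Omega_n\le L^C\big(\delta^{\alpha/(2m)}+R^{-3/2}\big),
\]
which is summable in $n$.
\end{proof}

The maps $(\theta,\omega)\mapsto(\theta+y\cdot\omega,\omega)$ preserve measure. By the Borel--Cantelli lemma, almost every $(\theta,\omega)\in\T\times\DC$ has the following property:
\begin{equation}\label{BC}
\text{for each }y\in\Z^d,\quad(\theta+y\cdot\omega,\omega)\in\Omega_n\text{ for only finitely many }n.
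\end{equation}
We fix such a pair, and from now on ``large'' may depend on it. Since $g_LL\ge g(L+1)$, Hypothesis ${\bf D}(L)$ shows that any solution of $H(\theta)\psi=E\psi$ satisfies
\begin{equation}\label{dec}
s_L(\theta+x\cdot\omega,E)>\eta\quad\Longrightarrow\quad|\psi(x)|\le e^{-g(L+1)}\|\psi\|_{x+Q_{L+1}}.
\end{equation}

\subsection{Anderson localization}
By Schnol's theorem, it is enough to prove the decay in Theorem \ref{main1}(1) for every nonzero solution of $H(\theta)\psi=E\psi$ with $E\in\mathcal I$ and $|\psi(x)|\le C_\psi(1+|x|)^d$. Property \eqref{BC} is translation invariant, so we may assume $\psi(0)\ne0$.

For all $n$ large in terms of $\psi$, the conclusion of \eqref{dec} fails at $x=0$. Hence $s_L(\theta,E)\le\eta$. By \eqref{BC}, the hypothesis of \eqref{dec} then holds for all $R\le|x|\le R^3$.

Let $R^2\le|x|\le2^{4m}R^2$. As $n$ varies, these ranges cover all large $|x|$. Starting from $x$, we can iterate \eqref{dec} at least $\lfloor(|x|-R)/(L+1)\rfloor$ times without leaving the annulus. This gives
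\[
|\psi(x)|\le C_\psi(1+2|x|)^de^{-g(|x|-R-L-1)}.
\]
Since $R+L=o(|x|)$ and $g=\frac12|\ln\varepsilon|$, part (1) follows.

\subsection{Dynamical localization}
By translation we may take $y=0$. Let $\{\psi_k\}$ be an orthonormal basis of eigenfunctions. For large $|x|$, choose $n$ with $R\le|x|\le R^3$. By \eqref{BC}, for each $k$ the hypothesis of \eqref{dec} holds at $0$ or at $x$. Moreover, $\sum_k|\psi_k(u)||\psi_k(u')|\le1$ for all $u,u'\in\Z^d$, by the Cauchy--Schwarz inequality. Hence
\[
\sup_t|\langle e_x,e^{-itH(\theta)}e_0\rangle|\le\sum_k|\psi_k(x)||\psi_k(0)|\le2|Q_{L+1}|e^{-g(L+1)}.
\]
By \eqref{par}, $L\ge(\ln|x|)^4$. So the right-hand side decays faster than any power of $|x|$. This proves (2) and completes the proof of Theorem \ref{main1}.\qed

\end{document}
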